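\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmy}{Theorem}
\renewcommand{\thethmy}{\Alph{thmy}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\PW}{\mathbb PW}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}

\title[Simple Spectrum without Product Structure]{Simple Lyapunov Spectrum for Generic Cocycles over Measures without Product Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

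\begin{document}

\begin{abstract}
We prove that for every ergodic measure of positive entropy of a $C^2$ diffeomorphism or a subshift, the multiplicities of the Lyapunov exponents are locally constant on an open and dense set of $C^r$ cocycles. We deduce that simple spectrum is open and dense for $\SL(2,\R)$ cocycles in every regularity $r>0$, and for $\SL(d,\R)$ cocycles whenever $r$ is below an explicit positive threshold. For subshifts and surfaces the threshold is half the dimension of the measure. No hyperbolicity, product structure, or fiber bunching is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A linear cocycle has simple Lyapunov spectrum when its exponents are pairwise distinct, so that its Oseledets splitting consists of lines. For independent random matrices this is the typical situation, by the theorems of Furstenberg \cite{F}, Guivarc'h and Raugi \cite{GR}, and Goldsheid and Margulis \cite{GM}. One would like to know how much of the independence is really needed.

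Bonatti, G\'omez-Mont and Viana \cite{BGV}, Bonatti and Viana \cite{BV}, Avila and Viana \cite{AV07}, and Viana \cite{V} carried the theory over to H\"older cocycles over hyperbolic systems. In their work the place of independence is taken by \emph{local product structure}: the past and the future of a typical point are independent up to a density. DeWitt and Mitsutani \cite{DM} showed that for an irreducible fiber-bunched cocycle, simplicity does not depend on the choice of a fully supported measure with continuous product structure.

Product structure is a severe restriction. It is used to pass from statements that hold almost everywhere to statements about closed loops of stable and unstable paths, such as homoclinic loops. For a general measure these loops are not available. Indeed, every ergodic system of finite entropy can be realized by a shift-invariant measure for which no two typical points are homoclinic \cite{OW75}. The goal of this paper is to replace product structure, and hyperbolicity with it, by positivity of entropy.

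Throughout, $f\colon X\to X$ is either a $C^2$ diffeomorphism of a closed manifold or a two-sided subshift on a finite alphabet, and $\mu$ is an ergodic invariant probability measure with entropy $h>0$. Let $\chi_+$ and $\chi_-$ be the top Lyapunov exponents of $f$ and $f^{-1}$. For a subshift with its usual metric, both are $\log 2$. Put
\[
\Delta(\mu)=h\Big(\frac1{\chi_+}+\frac1{\chi_-}\Big)>0 .
\]
For subshifts and for surfaces \cite{Y}, this is the dimension of $\mu$.

\begin{thmy}\label{thm:A}
Let $d\ge2$ and $0<r<\Delta(\mu)/2$. Then an open and dense set of cocycles in $C^r(X,\SL(d,\R))$ have simple Lyapunov spectrum with respect to $\mu$.
\end{thmy}

For example, on a subshift the only hypothesis is $h>r\log2$. Precise definitions are given in Section \ref{sec:defs}. The restriction on $r$ is needed only to produce a dense set of cocycles with simple spectrum. Openness comes from the following finer result, which treats one gap at a time and holds in every regularity.

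\begin{thmy}\label{thm:B}
Let $0<r\le\infty$ and $1\le k\le d-1$. Then the boundary of the set
\[
\{A\in C^r(X,\SL(d,\R)) : \lambda_k(A,\mu)>\lambda_{k+1}(A,\mu)\}
\]
is nowhere dense. Hence the multiplicities of the Lyapunov exponents are locally constant on an open and dense set, and wherever a gap holds densely, it holds on an open and dense set.
\end{thmy}

In dimension two, Avila \cite{A} proved that positive exponents are dense over every non-periodic base. Together with Theorem \ref{thm:B}, this gives a version of Furstenberg's theorem for all measures of positive entropy.

\begin{thmy}\label{thm:C}
Let $0<r\le\infty$. Then an open and dense set of cocycles in $C^r(X,\SL(2,\R))$ have a positive Lyapunov exponent with respect to $\mu$.
\end{thmy}

\begin{remark}
All three theorems fail for $r=0$. Away from uniformly hyperbolic cocycles, continuous $\SL(2,\R)$ cocycles with zero exponents are generic \cite{B}, while those with positive exponent are dense \cite{A}.
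\end{remark}

\subsection{Prior Results}
We first recall results that give \emph{open} sets of cocycles. Over a uniformly hyperbolic base, and for measures with product structure, an open and dense set of fiber-bunched cocycles have non-zero exponents \cite{BGV}. Simplicity follows from the pinching and twisting conditions of \cite{BV,AV07}. Viana \cite{V} removed fiber bunching: for every non-atomic ergodic hyperbolic measure with local product structure, non-zero exponents are open and dense among $C^r$ cocycles. He conjectured the same for simplicity. This was proved for fiber-bunched cocycles over hyperbolic SRB measures in \cite{BPV}. Over partially hyperbolic maps, see \cite{ASV} for accessible volume preserving systems and \cite{P,PV} for certain skew products. All of these works rely on product structure or on absolute continuity. For $d=2$, Theorem \ref{thm:C} removes both hyperbolicity and product structure from the open and dense statement of \cite{V}, for measures of positive entropy. Theorem \ref{thm:A} gives the conclusion of Viana's conjecture for $r<\Delta(\mu)/2$, again without either hypothesis.

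Over general bases the known results give \emph{density}. Knill \cite{K} proved that positive exponents are dense among bounded measurable $\SL(2,\R)$ cocycles, and Arnold and Cong \cite{AC} proved that simple spectrum is dense in $L^\infty$ in every dimension. Avila's theorem \cite{A} holds in all regularity classes, but its proof uses Kotani theory and does not give simplicity for $d\ge3$. Density does not formally imply openness, because exponents may be discontinuous in H\"older topologies \cite{BoV}.

\subsection{Discussion}
We use no periodic points and no loops. Suppose that cocycles $B_n$ with $\lambda_k=\lambda_{k+1}$ converge to a cocycle $B$ with $\lambda_k>\lambda_{k+1}$. Each $B_n$ has an invariant family of \emph{intersecting} pairs consisting of a $k$-plane and a $(d-k)$-plane. By Ledrappier's invariance principle \cite{L}, the distribution of the first plane is invariant under unstable holonomy, and that of the second under stable holonomy. Near a generic cocycle, these holonomies converge uniformly on sets of large measure. If $B$ satisfies a twisting condition, the two planes must then converge, with high probability, to the fast and slow Oseledets spaces of $B$. These do not intersect, which is a contradiction. The two holonomies are used separately, so the joint law of past and future plays no role. The twisting condition is produced by a random perturbation at all small scales.

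Passing to limits of invariant measures on projective bundles goes back to Furstenberg and Kifer \cite{FK}; see also \cite{BBB}. Holonomies on sets of large measure, uniform in the cocycle, come from \cite{V}. Like \cite{DM}, we think of twisting as a property of the distribution of Oseledets spaces along leaves. Proposition \ref{prop:stability} is an analogue of the stochastic stability theorem of \cite{LY91}, and Lemma \ref{lem:gap} is a variant of the gap estimate of Bednarski, DeWitt and Quas \cite{BDQ}. In those works the noise is renewed at each step, whereas ours is a fixed function on $X$.

We do not know whether Theorem \ref{thm:A} holds when $d\ge3$ and $r\ge\Delta(\mu)/2$. By Theorem \ref{thm:B}, it can only fail if there is a non-empty open set in which \emph{every} cocycle has a multiple exponent.

\subsection{Structure of Paper}
Section \ref{sec:defs} collects definitions and the consequences of positive entropy. In Section \ref{sec:random} we construct the random perturbation and show that it preserves gaps and is almost surely twisting. Sections \ref{sec:dirac} and \ref{sec:conclusion} prove Theorems \ref{thm:B} and \ref{thm:C}. Section \ref{sec:simple} proves Theorem \ref{thm:A}.

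\section{Background and Definitions}\label{sec:defs}

A subshift carries the metric $d(x,y)=2^{-\min\{|n|:x_n\ne y_n\}}$. On a subshift we take $r<\infty$, and $C^r$ means $r$-H\"older. On a manifold, $C^r$ has its usual meaning, with H\"older conditions when $r$ is not an integer. The space $\cC^r=C^r(X,\SL(d,\R))$ is completely metrizable. With $\beta=\min\{r,1\}$, each of its points has a neighborhood that is bounded in the $\beta$-H\"older norm.

For $n\ge0$ we write $A^n(x)=A(f^{n-1}x)\cdots A(x)$ and $A^{-n}(x)=A^n(f^{-n}x)^{-1}$. The iterates $A^{-n}$ form the \emph{inverse cocycle}, which is a $\beta$-H\"older cocycle over $f^{-1}$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Lyapunov Exponents}
Fix $1\le k\le d-1$. Let $W=\Lambda^k\R^d$, and write $\bA$ for the cocycle induced by $A$ on $W$. We regard $k$-planes as points of $\PW$, and often do not distinguish a non-zero vector from its line. Put
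\[
L_k(A)=\lambda_1+\dots+\lambda_k=\inf_n\frac1n\int\log\|\bA^n\|\,d\mu\ge0,
\]
with $L_0=L_d=0$. Each $L_j$ is upper semicontinuous, and the $k$-th gap is
\[
g_k(A)=\lambda_k-\lambda_{k+1}=2L_k-L_{k-1}-L_{k+1}.
\]

Let $E(x)\subseteq W$ be the top Oseledets space of $\bA$. At a regular point $x$, every $v\ne0$ satisfies $\lim_{t\to\infty}\frac1t\log\|\bA^{-t}(x)v\|\ge-L_k$, with equality exactly when $v\in E(x)$. If $g_k>0$, then $E(x)$ is the line given by the fast $k$-plane $U(x)$. In that case the sum $E^<(x)$ of the other Oseledets spaces of $\bA$ has exponents at most $L_k-g_k$, and $U(x)$ is transverse to the slow $(d-k)$-plane $S(x)$.

A \emph{lift} for $A$ is an $\bA$-invariant probability measure on $X\times\PW$ that projects to $\mu$. It is a \emph{top lift} if it is carried by $\{(x,v):v\in E(x)\}$.

\begin{lemma}\label{lem:perturbed}
Let $L=L_k(A)$ and $\epsilon>0$. There is a measurable function $K\ge1$ with $K\circ f^{\pm1}\le e^\epsilon K$ such that for a.e.\ $x$, all integers $s<t$, and all linear maps $C_u$ of $W$,
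\[
\|C_{t-1}\cdots C_s\|\le K(f^sx)\,e^{(L+\epsilon)(t-s)}\prod_{u=s}^{t-1}\big(1+K(f^{u+1}x)\|C_u-\bA(f^ux)\|\big).
\]
\end{lemma}

\begin{proof}
The Lyapunov norm $\|v\|_x=\sup_{n\ge0}e^{-(L+\epsilon)n}\|\bA^n(x)v\|$ satisfies $\|\bA(x)v\|_{fx}\le e^{L+\epsilon}\|v\|_x$. By the usual tempering argument, $\|v\|\le\|v\|_x\le K(x)\|v\|$ for a function $K$ as in the statement. Estimate each $C_u$ in these norms.
\end{proof}

\subsection{Unstable Partitions and Recurrence}
Positive entropy enters only through the next two lemmas. Both also hold for $f^{-1}$.

\begin{lemma}\label{lem:partition}
There are $\chi,\kappa>0$ and a measurable partition $\xi$, with conditional measures $\mu_x$, such that for a.e.\ $x$:
\begin{enumerate}
\item $f^{-1}\xi(x)\subseteq\xi(f^{-1}x)$, and $\bigvee_{n\ge0}f^{-n}\xi$ is the partition into points;
\item $d(f^{-t}x,f^{-t}y)\le C(x)e^{-\chi t}$ for all $y\in\xi(x)$ and $t\ge0$;
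\item $\mu_x(B(x,\rho))\le\rho^\kappa$ for all sufficiently small $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a subshift, take the local unstable sets. Then (3) follows from Birkhoff's theorem applied to $-\log\mu(x_1\mid x_0,x_{-1},\dots)$, whose integral is $h$. For a diffeomorphism, take the increasing generating partition subordinate to unstable manifolds constructed in \cite{LS} and \cite[Part I]{LY}. Each atom lies in a compact disc of an unstable manifold, which gives (2). By the entropy formula of \cite[Part II]{LY}, the measures $\mu_x$ have positive pointwise dimension when $h>0$.
\end{proof}

The next lemma is a standard consequence of the Ornstein--Weiss theorem \cite{OW93}; compare \cite{STV}. That theorem says that for an ergodic finite-valued process of entropy $h'$, the first recurrence time of the initial block of length $n$ is $e^{n(h'+o(1))}$ almost surely.

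\begin{lemma}\label{lem:recurrence}
\begin{enumerate}
\item There is $C_0>0$ such that for a.e.\ $x$ there is $c(x)>0$ with $d(f^tx,x)\ge c(x)|t|^{-C_0}$ for all $t\ne0$.
\item If $s<\Delta(\mu)$, then the measure of
\[
\mathcal R_{\rho,s}=\{x: d(f^tx,x)\le\rho\text{ for some }0<|t|\le\rho^{-s}\}
\]
tends to $0$ as $\rho\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$. Choose a finite partition $\mathcal P$ with entropy greater than $h-\epsilon$ such that the points within $u$ of the complement of their atom have measure $O(u)$. On a subshift use the partition by symbols. On a manifold use the partition generated by a cover by small balls, choosing each radius $R$ to be a point of differentiability of $R\mapsto\mu(B(z,R))$. By the Borel--Cantelli lemma, for a.e.\ $x$ and all $t$, the point $f^tx$ is at distance at least $c(x)(1+|t|)^{-2}$ from the complement of its atom.

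Let $n_\pm=\lfloor\log(1/\rho)/(\chi_\pm+\epsilon)\rfloor$. For a.e.\ $x$ and small $\rho$, the sets $f^{\pm t}B(x,2\rho)$ with $0\le t\le n_\pm$ have diameter at most $C(x)e^{-\epsilon n_\pm/2}$. On a manifold this is seen in Pesin charts. Hence all points of $B(x,2\rho)$ have the same $\mathcal P$-name as $x$ on $[-n_-,n_+]$, and a return to this ball is a recurrence of that name.

Applying the Ornstein--Weiss theorem to the block $[0,n_+]$, and in reversed time to the block $[-n_-,0]$, gives (1). By stationarity, the forward and backward recurrence times of the whole block $[-n_-,n_+]$ exceed $e^{(h-2\epsilon)(n_-+n_+)}$ with probability tending to $1$. For $\epsilon$ small enough this is larger than $\rho^{-s}$, which gives (2).
\end{proof}

Fix $c_0>0$ such that the set $G$ where Lemma \ref{lem:recurrence}(1) holds with $c(x)=c_0$ has positive measure. For $x\in G$, let $\tau_n(x)$ be the time of the $n$-th return to $G$, with $\tau_0=0$. By Kac's lemma, $\int_G\tau_n\,d\mu=n$.

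\subsection{Invariant $u$-states}
For a cocycle $B$, points $x,y\in X$, and $t\ge0$, define
\[
M_t(x,y)=\bB^t(f^{-t}y)\,\bB^{-t}(x).
\]
Then
\begin{equation}\label{eq:telescope}
M_{t+1}-M_t=\bB^t(f^{-t}y)\big(\bB(f^{-t-1}y)\bB(f^{-t-1}x)^{-1}-I\big)\bB^{-t}(x).
\end{equation}
Without fiber bunching, the maps $M_t$ need not converge. They do converge on the top Oseledets space.

We will use the invariance principle in the following form \cite[Theorem 1]{L}; see also \cite{AV10}. Let $T$ be an invertible ergodic transformation of a Lebesgue probability space, and let $\mathcal F$ be a generating $\sigma$-algebra with $T^{-1}\mathcal F\subseteq\mathcal F$. Consider a log-integrable $\mathcal F$-measurable matrix cocycle over $T$ whose exponents are all equal. Then every invariant probability measure of the projective cocycle over the given measure has an $\mathcal F$-measurable disintegration.

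\begin{proposition}\label{prop:ustate}
Let $B$ be a H\"older cocycle and let $m$ be a top lift for $B$, with disintegration $\{m_x\}$. For a.e.\ $x$ and $\mu_x$-a.e.\ $y$, the limit
\[
H_{xy}v=\lim_{t\to\infty}M_t(x,y)v,\qquad v\in E(x),
\]
defines an isomorphism $E(x)\to E(y)$ with inverse $H_{yx}$, and $(H_{xy})_*m_x=m_y$.
\end{proposition}

\begin{proof}
Let $L=L_k(B)$ and $\epsilon=\beta\chi/10$. Fix a typical point $x$. The constants below depend on $x$, but not on $y\in\xi(x)$. By Lemmas \ref{lem:perturbed} and \ref{lem:partition}(2),
\[
\|\bB^{u-t}(f^{-u}y)\|\le C(x)e^{(L+\epsilon)(u-t)+\epsilon u}\qquad(0\le t\le u).
\]
For $v\in E(x)$ we also have $\|\bB^{-u}(x)v\|\le C(x)e^{-(L-\epsilon)u}\|v\|$. The middle factor in \eqref{eq:telescope} has norm at most $C(x)e^{-\beta\chi t}$. Summing \eqref{eq:telescope}, we find that $w=H_{xy}v$ exists and that
\begin{equation}\label{eq:shadow}
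\|\bB^{-t}(y)w-\bB^{-t}(x)v\|\le C(x)e^{-(L+\beta\chi/2)t}\|v\|\qquad(t\ge0).
\end{equation}

Suppose $y$ is regular. Then \eqref{eq:shadow} shows that $w\in E(y)$. Moreover, $w$ is the only vector for which the left side of \eqref{eq:shadow} decays at an exponential rate faster than $e^{-Lt}$. It follows that $H_{yz}H_{xy}=H_{xz}$ and that the maps $H$ intertwine the inverse cocycle. Taking $t=0$ in \eqref{eq:shadow} bounds $\|H_{xy}\|$ uniformly in $y$. Taking one large $t$, for which the right side is less than half of $\|\bB^{-t}(x)v\|$, bounds $\|H_{xy}^{-1}\|$ uniformly in $y$.

Choose a measurable frame of $E$ that is orthonormal at one point of each atom and is extended over the atom by $H$. In this frame the inverse cocycle is constant on atoms. The distortion of the frame is bounded by a finite function $D$ that is constant on atoms. Let $T$ be the first return map of $f^{-1}$ to a set $\{D\le D_0\}$ of positive measure, and let $\mathcal F$ be the $\sigma$-algebra of unions of atoms. By Lemma \ref{lem:partition}(1), $\mathcal F$ is generating and $T^{-1}\mathcal F\subseteq\mathcal F$. The induced cocycle on $E$ is $\mathcal F$-measurable and has a single exponent. It is log-integrable, because $B$ is bounded and the return time is integrable. By the invariance principle, $m_x$ is constant on atoms in our frame over $\{D\le D_0\}$. Let $D_0\to\infty$.
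\end{proof}

\section{Random Perturbations and Distribution of Oseledets Subspaces}\label{sec:random}

For each large $j$, choose a maximal $2^{-j}$-separated set $Z_j\subseteq X$. For $z\in Z_j$, choose $\phi_{j,z}\colon X\to[0,1]$ equal to $1$ on the closed ball of radius $2^{-j}$ about $z$, vanishing outside the ball of radius $2^{1-j}$, and with $\|\phi_{j,z}\|_{C^r}\le C_r2^{jr}$ for each finite $r$. For fixed $j$, the supports have bounded overlap. Let $Y_{j,z}$ be independent random variables, uniformly distributed in the unit ball of $\mathfrak{sl}(d,\R)$. For $0<\delta\le1$, put
\[
N_j^\delta(x)=\prod_{z\in Z_j}\exp\big(\delta\phi_{j,z}(x)Y_{j,z}\big),
\]
where the factors are taken in a fixed order. Then $\|N_j^\delta-I\|_{C^r}\le C_r\delta2^{jr}$.

\begin{definition}
Let $\delta_j=2^{-j^2}$. The \emph{$J$-perturbation} of $A$ is the random cocycle
\[
B=A\,N_J^{\delta_J}N_{J+1}^{\delta_{J+1}}N_{J+2}^{\delta_{J+2}}\cdots.
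\]
\end{definition}

As $J\to\infty$, we have $B\to A$ in $\cC^r$ uniformly in the random variables, also when $r=\infty$. Furthermore $\|B-A\|_{C^0}\le C2^{-J^2}$. We always assume $J$ is large. The symbols $\Prob$ and $\E$ refer to the variables $Y_{j,z}$.

We say that $y$ is \emph{$j$-isolated} from a set $\Gamma$ if $d(y,\Gamma)>2^{2-j}$. In that case choose $z\in Z_j$ with $\phi_{j,z}(y)=1$, and call $Y=Y_{j,z}$ the \emph{variable of $y$}. The values of $B$ on $\Gamma$ do not depend on $Y$, while for $j\ge J$,
\begin{equation}\label{eq:site}
B(y)=P\,e^{\delta_jY}Q,\qquad\|Q^{\pm1}\|\le2,
\end{equation}
where $P$ and $Q$ do not depend on $Y$.

\begin{lemma}\label{lem:anti}
There are $c_1,C>0$, depending only on $d$, with the following property. Let $Y$ be uniform in the unit ball of $\mathfrak{sl}(d,\R)$, let $0<\delta\le1$, let $R\ne0$ be a linear map of $W$, and let $w\in W\setminus\{0\}$. Then for $u>0$,
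\[
\Prob\big(\|R\,(\Lambda^ke^{\delta Y})w\|\le u\|R\|\|w\|\big)\le C\delta^{-d^2}u^{c_1}.
\]
Consequently, $\E\log\|R(\Lambda^ke^{\delta Y})w\|\ge\log(\|R\|\|w\|)-C\log(2/\delta)$.
\end{lemma}

\begin{proof}
There is a unit covector $\eta$ with $\|Rw'\|\ge\|R\|\,|\eta(w')|$ for all $w'$. Consider the functions $Z\mapsto\eta((\Lambda^ke^Z)w)$ on $\mathfrak{sl}(d,\R)$, where $\eta$ and $w$ have norm $1$. They form a compact subset of a finite-dimensional space of real analytic functions. None of them vanishes identically, because $W$ is an irreducible representation of $\SL(d,\R)$. By the Weierstrass preparation theorem and compactness, the subset of the unit ball where such a function has modulus at most $u$ has volume at most $Cu^{c_1}$. The density of $\delta Y$ is at most $C\delta^{-d^2}$, which gives the first estimate. The second follows by integration.
\end{proof}

\subsection{Stability of Gaps}
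We first show that the expected exponents of a $J$-perturbation $B$ can be read off at a finite time. Define
\[
a_n^k=\int_G\E\log\|\bB^{\tau_n(x)}(x)\|\,d\mu(x).
\]

\begin{proposition}\label{prop:finite}
There is a constant $C$, independent of $A$, $J$ and $n$, such that
\[
\frac{a_n^k}n-C\,\frac{J^2+\log^2(2n)}n\le\E L_k(B)\le\frac{a_n^k}n.
\]
\end{proposition}

\begin{proof}
By Kingman's theorem for the return map to $G$, the sequence $a_n^k/n$ converges to $\E L_k(B)$ and is bounded below by it.

Fix $x\in G$ and put $y=f^{\tau_n(x)}x\in G$. Let $j\ge J$ be minimal with $2^{2-j}<c_0\tau_{2n}(x)^{-C_0}$. By the definition of $G$, the point $y$ is $j$-isolated from the other points $f^tx$ with $0\le t<\tau_{2n}(x)$. Let $Y$ be its variable, and condition on all the other variables. Then $\bB^{\tau_n(x)}(x)$ is fixed, and by \eqref{eq:site},
\[
\bB^{\tau_n(y)}(y)=R\,\Lambda^k(e^{\delta_jY}Q)
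\]
with $R$ and $Q$ fixed. The norm of this map is comparable to $\|R\|$. Apply Lemma \ref{lem:anti} to $w=(\Lambda^kQ)\bB^{\tau_n(x)}(x)v$, where $v$ is a unit vector most expanded by $\bB^{\tau_n(x)}(x)$. After removing the conditioning we get
\[
\E\log\|\bB^{\tau_{2n}(x)}(x)\|\ge\E\log\|\bB^{\tau_n(x)}(x)\|+\E\log\|\bB^{\tau_n(y)}(y)\|-Cj^2.
\]

Now $j\le J+C\log(3\tau_{2n}(x))$, and $u\mapsto\log^2(3u)$ is concave for $u\ge1$. By Jensen's inequality, $\int_Gj^2\,d\mu\le C(J^2+\log^2(2n))$. The return map preserves $\mu|_G$, so
\[
a_{2n}^k\ge2a_n^k-C\big(J^2+\log^2(2n)\big).
\]
Divide by $2n$ and sum these inequalities for $n,2n,4n,\dots$.
\end{proof}

\begin{proposition}\label{prop:stability}
If $g_k(A)>0$, then for all large $J$ the $J$-perturbation of $A$ satisfies $g_k(B)>0$ with positive probability.
\end{proposition}

\begin{proof}
Let $L=L_k(A)$ and fix $0<\gamma<1$. Put $n=\lceil J^2/\gamma\rceil$, so that $\|\bB-\bA\|_{C^0}\le C2^{-\gamma n}$. Apply Lemma \ref{lem:perturbed} to $A$ with $\epsilon=\gamma\mu(G)/10$. For a.e.\ $x\in G$, the time $\tau=\tau_n(x)$ is asymptotic to $n/\mu(G)$. Thus for large $J$ the product in that lemma is at most $2$ on the interval $[0,\tau]$, and
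\[
\|\bB^\tau(x)-\bA^\tau(x)\|\le\sum_{u<\tau}\|\bA^{\tau-u-1}(f^{u+1}x)\|\,\|\bB-\bA\|_{C^0}\,\|\bB^u(x)\|\le C(x)\,\tau\, e^{(L+2\epsilon)\tau}2^{-\gamma n}.
\]
On the other hand, $\|\bA^\tau(x)\|\ge e^{(L-\epsilon)\tau}$ for large $J$. By the choice of $\epsilon$, it follows that $\|\bB^\tau(x)\|\ge\frac12\|\bA^\tau(x)\|$ for all large $J$ and all values of the variables.

The integrand in $a_n^k$ is non-negative, so Fatou's lemma gives $\liminf_Ja_n^k/n\ge L$. Proposition \ref{prop:finite} then gives $\liminf_J\E L_k(B)\ge L-C\gamma$, and $\gamma$ is arbitrary. Since $L_{k-1}$ and $L_{k+1}$ are upper semicontinuous, $\liminf_J\E g_k(B)\ge g_k(A)>0$.
\end{proof}

\subsection{Distribution of Oseledets Subspaces}
The following condition says that a vector transported along an unstable leaf almost never lands in the slow hyperplane. We state it at finite times, so that it makes sense without holonomies.

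\begin{definition}\label{def:twisting}
Let $c>0$ and $v\in W\setminus\{0\}$. A point $y$ is \emph{$(c,t)$-slow} for $(x,v)$ if
\[
\|\bB^t(y)M_t(x,y)v\|\le e^{-ct}\,\|\bB^t(y)\|\,\|M_t(x,y)v\|.
\]
The cocycle $B$ is \emph{$k$-twisting} if for every $c>0$, for a.e.\ $x$, and for every $v\ne0$,
\[
\mu_x\{y:y\text{ is $(c,t)$-slow for $(x,v)$ for all large }t\}=0.
\]
\end{definition}

\begin{proposition}\label{prop:twisting}
Almost surely, the $J$-perturbation $B$ of $A$ is $k$-twisting, and its inverse cocycle is $(d-k)$-twisting over $f^{-1}$.
\end{proposition}

\begin{proof}
It suffices to treat each rational $c>0$. Let $N$ be a large integer, chosen below. Draw $x$ according to $\mu$, and then draw $y_1,\dots,y_N$ independently according to $\mu_x$. For each $t$ let $j=\lceil t^{1/4}\rceil$.

We claim that for almost every such tuple and all large $t$, each $y_i$ is $j$-isolated from the points
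\[
f^sy_i\ \ (0<|s|\le t),\qquad f^sy_{i'}\ \ (|s|\le t,\ i'\ne i),\qquad f^{-s}x\ \ (1\le s\le t).
\]
For the first family this is Lemma \ref{lem:recurrence}(1). The other two families contain at most $3Nt$ points, and given $x$ they are independent of $y_i$. Consider the set of $y\in\xi(x)$ for which Lemma \ref{lem:partition}(3) holds at all radii below some $\rho_0$. For large $t$, the part of this set within $2^{2-j}$ of any given point has $\mu_x$-measure at most $2^{(4-j)\kappa}$. Since $\sum_tt\,2^{-\kappa t^{1/4}}<\infty$, the claim follows from the Borel--Cantelli lemma on letting $\rho_0\to0$.

Fix such a tuple and a large $t$. Let $\mathcal E_t$ be the event that there is a unit vector $v$ such that all the $y_i$ are $(c,t)$-slow for $(x,v)$. The maps $M_t^{\pm1}$ have norm at most $e^{Ct}$. So there is $C_1$, independent of $N$ and $t$, such that on $\mathcal E_t$ the $N$ inequalities hold up to a factor $3$ for some $v$ in a fixed $e^{-C_1t}$-net of the unit sphere of $W$.

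Let $Y_1,\dots,Y_N$ be the variables of $y_1,\dots,y_N$, and condition on all the others. By the claim, the $Y_i$ are distinct, the maps $M_t(x,y_i)$ are fixed, and
\[
\bB^t(y_i)=R_i\,\Lambda^k(e^{\delta_jY_i}Q_i)
\]
with $R_i$ and $Q_i$ fixed and $\|Q_i^{\pm1}\|\le2$. For a fixed $v$ the $N$ inequalities are therefore independent. By Lemma \ref{lem:anti}, each has probability at most $C\delta_j^{-d^2}e^{-c_1ct}$. As $\delta_j=e^{-o(t)}$, we obtain for large $t$
\[
\Prob(\mathcal E_t)\le C\exp\big(C_1t\dim W-c_1cNt/2\big).
\]
Choose $N$ so that the right side tends to $0$. Then the event that $\mathcal E_t$ holds for all large $t$ has probability zero.

By Fubini's theorem, the following holds for almost every $B$ and a.e.\ $x$. The tuples $(y_1,\dots,y_N)$ for which $\mathcal E_t$ holds for all large $t$ form a $\mu_x^N$-null set. For every $v$, this null set contains the $N$-th power of the set in Definition \ref{def:twisting}. Hence $B$ is $k$-twisting.

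For the inverse cocycle, use the partition of Lemma \ref{lem:partition} for $f^{-1}$ and the variables of the points $f^{-1}y_i$. Since $f^{\pm1}$ is Lipschitz and $-Y$ has the same law as $Y$, the proof is the same.
\end{proof}

\section{Convergence to a Dirac Measure}\label{sec:dirac}

Throughout this section $A_0$ is a point of continuity of $L_k$ on $\cC^r$. We show that near $A_0$, limits of top lifts put most of their mass on the fast Oseledets space. Continuity is used to make the convergence in Proposition \ref{prop:ustate} uniform.

Given a top lift $m$ for $B$, draw $(x,v)$ according to $m$, then draw $y$ according to $\mu_x$ independently of $v$, and put $v^*=H_{xy}v$. Let $\widehat m$ be the law of $(x,y,v,v^*)$ on $X^2\times(\PW)^2$. By Proposition \ref{prop:ustate}, the pair $(y,v^*)$ also has law $m$.

\begin{lemma}\label{lem:uniform}
There are a neighborhood $\cV$ of $A_0$ and constants $c_2,C_2>0$ such that for every $B\in\cV$ and every top lift $m$ for $B$, the inequalities
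\begin{equation}\label{eq:uniform}
\dist_{\PW}\big(v^*,M_t(x,y)v\big)\le C_2e^{-c_2t}\qquad\text{for all }t\ge0
\end{equation}
hold on a set of $\widehat m$-measure at least $9/10$.
\end{lemma}

\begin{proof}
Let $L=L_k(A_0)$, $\epsilon=\beta\chi/4$ and $\eta=\epsilon/300$. By Kingman's theorem there is $N$ such that $\varphi_B=\frac1N\log\|\bB^N\|$ satisfies $\|\varphi_B-L\|_{L^1(\mu)}<\eta$ for $B=A_0$. Choose a neighborhood $\cV$, bounded in the $\beta$-H\"older norm, on which this inequality persists and $|L_k(B)-L|<\eta$.

Let $B\in\cV$ and let $m$ be a top lift. The function
\[
\psi(x,v)=\frac1N\log\frac{\|\bB^N(x)v\|}{\|v\|}
\]
satisfies $\psi\le\varphi_B$ and $\int\psi\,dm=L_k(B)$. Therefore
\[
\|\psi-L\|_{L^1(m)}\le\int(\varphi_B-\psi)\,dm+\|\varphi_B-L\|_{L^1(\mu)}<3\eta.
\]
Apply the maximal ergodic inequality to $|\varphi_B-L|$ and $|\psi-L|$, for the $(-N)$-th iterate of the projective cocycle. Outside a set of $m$-measure $2/100$, all Birkhoff averages of both functions are at most $\epsilon$. Discard also a set of measure $1/100$ where the constant in Lemma \ref{lem:partition}(2) is large. We call the remaining pairs $(x,v)$ \emph{good}. They satisfy, for all $t\ge0$ and $y\in\xi(x)$,
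\begin{gather*}
\|\bB^t(f^{-t}x)\|\le Ce^{(L+\epsilon)t},\qquad\|\bB^{-t}(x)v\|\le Ce^{-(L-\epsilon)t}\|v\|,\\
d(f^{-t}x,f^{-t}y)\le Ce^{-\chi t},
\end{gather*}
where $C$ depends on neither $B$ nor $m$.

With $\widehat m$-probability at least $94/100$, both $(x,v)$ and $(y,v^*)$ are good. In that case \eqref{eq:telescope} gives
\[
\|M_t(x,y)v-H_{xy}v\|\le C'e^{-\beta\chi t/2}\|v\|\qquad(t\ge0).
\]
Taking $t=0$ gives $\|H_{xy}v\|\le(1+C')\|v\|$. Exchanging the two pairs gives $\|v\|\le(1+C')\|H_{xy}v\|$. These estimates imply \eqref{eq:uniform} with $c_2=\beta\chi/2$.
\end{proof}

\begin{proposition}\label{prop:dirac}
Let $B\in\cV$ be $k$-twisting with $g_k(B)>0$, and let $U$ be its fast $k$-plane. Suppose that $B_n\to B$ in $\cC^r$, and that top lifts $m_n$ for $B_n$ converge weakly to $m$. Then
\[
m\{(x,v):v=U(x)\}\ge9/10.
\]
\end{proposition}

\begin{proof}
The measure $m$ is a lift for $B$. The forward and backward Birkhoff averages of $\log(\|\bB(x)v\|/\|v\|)$ agree $m$-almost everywhere. If $v\notin E^<(x)$, they equal $L_k(B)$, and so $v\in E(x)$. Thus $m$-almost every pair satisfies either $v=U(x)$ or $v\in E^<(x)$. Suppose for a contradiction that the second alternative has measure greater than $1/10$.

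Pass to a subsequence along which $\widehat m_n$ converges to a measure $\widehat m$. It has the following properties.
\begin{enumerate}
\item[(a)] Both $(x,v)$ and $(y,v^*)$ have law $m$.
\item[(b)] Given $(x,v)$, the point $y$ has law $\mu_x$.
\item[(c)] With probability at least $9/10$, the inequalities \eqref{eq:uniform} hold for the maps $M_t$ of $B$.
\end{enumerate}
Property (a) is immediate. For (b), take continuous functions $\phi(x,v)$ and $\theta(y)$, and put $\bar\theta(x)=\int\theta\,d\mu_x$. Then $\int\phi\theta\,d\widehat m_n=\int\phi\bar\theta\,dm_n$. The right side converges to $\int\phi\bar\theta\,dm$, because all the $m_n$ project to $\mu$ and $\bar\theta$ can be approximated in $L^1(\mu)$ by continuous functions. For (c), note that each inequality in \eqref{eq:uniform} is a closed condition, and that for fixed $t$ the maps $M_t$ of $B_n$ converge uniformly on $X^2$ to those of $B$.

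By (a) and (c), with positive $\widehat m$-probability \eqref{eq:uniform} holds, $y$ is regular, and $v^*\in E^<(y)$. Take $\|v^*\|=1$, and let $w_t$ be the unit vector on the line $M_t(x,y)v$ nearest to $v^*$. With $c=\frac12\min\{c_2,g_k(B)\}$, we have for all large $t$
\[
\|\bB^t(y)w_t\|\le\|\bB^t(y)v^*\|+Ce^{-c_2t}\|\bB^t(y)\|\le e^{-ct}\|\bB^t(y)\|.
\]
So $y$ is $(c,t)$-slow for $(x,v)$ for all large $t$. By (b) and the twisting condition, this event has probability zero. This is a contradiction.
\end{proof}

\section{Conclusion of Proof of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\mathcal U\subseteq\cC^r$ be open and non-empty. We must find a non-empty open subset of $\mathcal U$ on which either $g_k=0$ everywhere or $g_k>0$ everywhere.

The function $L_k$ is upper semicontinuous on a Baire space, so it has a point of continuity $A_0\in\mathcal U$. The sum of the top $d-k$ exponents of the inverse cocycle is also $L_k$. Hence the results of Section \ref{sec:dirac} apply both to $k$-planes over $f$ and to $(d-k)$-planes for the inverse cocycle over $f^{-1}$. Let $\cV\subseteq\mathcal U$ be an open neighborhood of $A_0$ that serves for both.

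If $g_k$ vanishes on $\cV$ we are done. Otherwise choose $A\in\cV$ with $g_k(A)>0$. By Propositions \ref{prop:stability} and \ref{prop:twisting}, there is a $k$-twisting cocycle $B\in\cV$ with $g_k(B)>0$ whose inverse cocycle is $(d-k)$-twisting. We claim that $g_k>0$ on a neighborhood of $B$. Suppose instead that $B_n\to B$ and $g_k(B_n)=0$.

\medskip\noindent\textbf{Step 1:} \emph{Intersecting planes for $B_n$.} Write the Oseledets splitting of $B_n$ as $\R^d=F^+\oplus F\oplus F^-$. Here $F$ has exponent $\lambda_k=\lambda_{k+1}$, while $F^+$ and $F^-$ collect the larger and the smaller exponents. Let $e=\dim F$ and $a=k-\dim F^+$, so that $1\le a\le e-1$.

The bundle of full flags $F_1\subset\dots\subset F_e=F$ has compact fibers, so it carries an invariant probability measure projecting to $\mu$. To each flag associate the planes
\[
V=F^+\oplus F_a,\qquad V'=F_{e-a}\oplus F^-.
\]
They have dimensions $k$ and $d-k$, and both contain $F_1$. Let $\nu_n$ be the law of $(x,V,V')$. Its $(x,V)$-marginal is a top lift for $B_n$. Its $(x,V')$-marginal is a top lift, on $\Lambda^{d-k}\R^d$, for the inverse cocycle.

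\medskip\noindent\textbf{Step 2:} \emph{The limit.} Let $\nu$ be a weak limit of a subsequence of $\nu_n$. The condition $V\cap V'\ne0$ is closed, so it holds $\nu$-almost surely. Let $U$ and $S$ be the fast $k$-plane and the slow $(d-k)$-plane of $B$. Applying Proposition \ref{prop:dirac} to each marginal, we get
\[
\nu\{V=U(x)\}\ge9/10,\qquad\nu\{V'=S(x)\}\ge9/10.
\]
Hence $U(x)\cap S(x)\ne0$ on a set of positive measure. This contradicts Oseledets' theorem and proves the claim.

\medskip
Thus the boundary of $\{g_k>0\}$ is nowhere dense. Off the union of these $d-1$ boundaries, the multiplicities are locally constant. If $\{g_k>0\}$ is dense in an open set, then it contains the complement of its boundary in that set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Avila's theorem \cite[Theorem 1]{A} states that if a homeomorphism of a compact space is not periodic on the support of an invariant measure, then cocycles with positive exponent are dense in every ample space of continuous $\SL(2,\R)$ cocycles. The ample spaces include the H\"older and $C^r$ classes, $r\le\infty$. Since $h>0$, the map $f$ is not periodic on the support of $\mu$. Now apply Theorem \ref{thm:B} with $d=2$ and $k=1$.
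\end{proof}

\section{Simplicity of Spectrum}\label{sec:simple}

To prove Theorem \ref{thm:A} it remains to show that each gap holds densely. We add one more layer of noise, as large as the $C^r$ norm allows. Until an orbit returns to a place it has already visited, this layer acts like independent noise. The next lemma says that independent noise of size $\delta$ separates singular values at rate $\delta^2$. It is a variant of the theorem of \cite{BDQ}, and like that paper we work on a bundle of flags. We include a proof because we need to allow unbounded matrices between the perturbations.

\begin{lemma}\label{lem:gap}
There are $c,C>0$, depending only on $d$, such that the following holds for all small $\delta>0$. Let $M_0,\dots,M_n\in\SL(d,\R)$, and let $Y_1,\dots,Y_n$ be independent and uniform in the unit ball of $\mathfrak{sl}(d,\R)$. Then the singular values of
\[
\Pi=M_ne^{\delta Y_n}M_{n-1}\cdots M_1e^{\delta Y_1}M_0
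\]
satisfy
\[
\E\log\frac{\sigma_k(\Pi)}{\sigma_{k+1}(\Pi)}\ge c\,\delta^2n-C.
\]
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the manifold of flags $F=(V_{k-1}\subset V_k\subset V_{k+1})$, with its rotation invariant probability measure $dF$. Forgetting $V_k$ makes $\mathcal F$ a bundle whose fibers are the projective lines $\mathbb P(V_{k+1}/V_{k-1})$. Write $|g|_V$ for the Jacobian of $g$ on a subspace $V$. The derivative of $g$ along the fiber at $F$ has modulus
\[
\mathcal J(g,F)=\frac{|g|_{V_{k-1}}\,|g|_{V_{k+1}}}{|g|_{V_k}^2}.
\]
By the singular value decomposition and rotation invariance, $\int\log|g|_{V_i}\,dF=\log\|\Lambda^ig\|+O(1)$ uniformly in $g$. Together with Jensen's inequality, this gives
\begin{equation}\label{eq:jensen}
\E\log\frac{\sigma_k(\Pi)}{\sigma_{k+1}(\Pi)}\ge-\E\int\log\mathcal J(\Pi,F)\,dF-C\ge-2\log\E\int\mathcal J(\Pi,F)^{1/2}\,dF-C.
\end{equation}

For a bounded Borel function $u$ on $\mathcal F$, let $\|u\|_*$ be the supremum of its $L^2$ norms on the fibers. Define $(U_gu)(F)=\mathcal J(g,F)^{1/2}u(gF)$. These operators are isometries for $\|\cdot\|_*$, and $U_{gg'}=U_{g'}U_g$. Put $T=\E\,U_{\exp(\delta Y)}$. We claim that
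\begin{equation}\label{eq:contraction}
\|Tu\|_*\le(1-c\delta^2)\|u\|_*.
\end{equation}
Given this, the function
\[
\E\,\mathcal J(\Pi,\cdot)^{1/2}=U_{M_0}TU_{M_1}\cdots TU_{M_n}1
\]
has norm at most $(1-c\delta^2)^n$, and the lemma follows from \eqref{eq:jensen}.

To prove \eqref{eq:contraction}, fix a fiber $(V_{k-1},V_{k+1})$. Let $\SL(2,\R)$ act on the plane $V_{k+1}\cap V_{k-1}^\perp$, and trivially on the orthogonal complement of that plane. This group preserves the fiber, and the operators $U_s$ act unitarily on its $L^2$ space. Let $s_+(t)$ and $s_-(t)$ be the upper and lower unipotent one-parameter subgroups.

The elements $s_\pm(1)$ have no common invariant probability measure on the projective line. Hence there is $c_3>0$ such that
\[
\max_\pm\|U_{s_\pm(1)}w-w\|_{L^2}\ge c_3\|w\|_{L^2}
\]
for all $w$. Indeed, a sequence of almost invariant unit vectors $w$ would give measures $|w|^2d\theta$ accumulating on an invariant one. For each integer $q\ge1$, the triangle inequality gives the same estimate for $s_\pm(1/q)$ with constant $c_3/q$. Let $s$ be uniformly distributed on the three elements $I$, $s_+(1/q)$, $s_-(1/q)$. By the parallelogram law,
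\begin{equation}\label{eq:three}
\|\E\,U_sw\|_{L^2}\le(1-cq^{-2})\|w\|_{L^2}.
\end{equation}

Take $q=\lceil C/\delta\rceil$ with $C$ large, and let $Y'$ be an independent copy of $Y$. The law of $e^{\delta Y'/2}s$ is supported in the support of the law of $e^{\delta Y}$. Its Haar density is at most $C\delta^{1-d^2}$, while that of $e^{\delta Y}$ is at least $c\delta^{1-d^2}$ on its support. So the law of $e^{\delta Y}$ dominates $c_4$ times the law of $e^{\delta Y'/2}s$, where $c_4>0$ depends only on $d$. On our fiber, apply \eqref{eq:three} to $w=\E\,U_{\exp(\delta Y'/2)}u$, and bound the remaining part of $Tu$ trivially. The $L^2$ norm of $Tu$ on the fiber is then at most
\[
\big(c_4(1-cq^{-2})+1-c_4\big)\|u\|_*.
\]
The constants do not depend on the fiber, so \eqref{eq:contraction} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:B}, it suffices to show for each $k$ that $\{g_k>0\}$ is dense in $\cC^r$. Fix $A\in\cC^r$ and choose exponents with
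\[
2r<2r'<s'<s<\Delta(\mu).
\]
For large $J$, put $\delta=2^{-r'J}$, $\rho=2^{2-J}$ and $n=\lceil2^{s'J}\rceil$. Let $\widetilde N$ be an independent copy of $N_J^\delta$, and let $B$ be the $J$-perturbation of $A\widetilde N$. Since $r'>r$, we have $B\to A$ in $\cC^r$ as $J\to\infty$, uniformly in the random variables. Expectations now include the variables of $\widetilde N$.

Apply Proposition \ref{prop:finite} conditionally on $\widetilde N$, using the lower bound for $L_k$ and the upper bounds for $L_{k-1}$ and $L_{k+1}$. This gives
\begin{equation}\label{eq:final}
n\,\E g_k(B)\ge\int_G\E\log\frac{\sigma_k}{\sigma_{k+1}}\big(B^{\tau_n(x)}(x)\big)\,d\mu(x)-CJ^2.
\end{equation}

We have $\int_G\tau_n\,d\mu=n=o(\rho^{-s})$, and $\mu(\mathcal R_{\rho,s})\to0$ by Lemma \ref{lem:recurrence}(2). The return map preserves $\mu|_G$. So by Markov's inequality, for large $J$ the following two conditions hold on a subset of $G$ of measure at least $\mu(G)/2$:
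\begin{enumerate}
\item $\tau_n(x)\le\rho^{-s}$;
\item at least $n/2$ of the points $f^{\tau_i(x)}x$, $0\le i<n$, lie outside $\mathcal R_{\rho,s}$.
\end{enumerate}
For such $x$, each of the points in (2) is $J$-isolated from the rest of the orbit segment $\{f^tx:0\le t<\tau_n(x)\}$. Its variable in $\widetilde N$ therefore occurs exactly once in the product $B^{\tau_n(x)}(x)$, as a factor $e^{\delta Y}$. Conditionally on all the other variables, this product has the form in Lemma \ref{lem:gap}, with at least $n/2$ random factors.

The integrand in \eqref{eq:final} is non-negative at the remaining points of $G$. We conclude that
\[
n\,\E g_k(B)\ge c\,\delta^2n-CJ^2\ge c\,2^{(s'-2r')J}-CJ^2,
\]
which is positive for large $J$. Thus $A$ is a limit of cocycles with $g_k>0$.
\end{proof}

The number $\Delta(\mu)$ was used only through Lemma \ref{lem:recurrence}(2). Theorem \ref{thm:A} therefore holds whenever $\mu(\mathcal R_{\rho,s})\to0$ for some $s>2r$.

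\end{document}
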